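\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dto}{\dashrightarrow}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\vol}{vol}

\title{A sharp bound on the degree of irrationality of smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X\subset\PP^{n+1}$ be any smooth complex hypersurface whose degree $d$ is large compared to $n$. We show that the degree of irrationality of $X$ is $d-1$ or $d-2$. The previous lower bound was $d-n$, and the value $d-2$ occurs in every even dimension. The theorem comes from a statement about families of lines that cover projective space once. We show that the lines of a counterexample must cluster into grains of bounded degree, and we reach a contradiction by examining a joint hairbrush inside one grain.
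\end{abstract}

\section{Introduction}

The \emph{degree of irrationality} $\irr(X)$ of a complex variety $X$ of dimension $n$ is the least degree of a dominant rational map $X\dto\PP^n$. If $X\subset\PP^{n+1}$ is a smooth hypersurface of degree $d\geq2$, then projection from a point of $X$ gives $\irr(X)\leq d-1$. Our main result says that when $d$ is large, no other map saves more than one further unit.

\begin{thm}\label{mainThm}
For each $n\geq2$ there is a number $d_0(n)$ such that every smooth hypersurface $X\subset\PP^{n+1}$ of degree $d\geq d_0(n)$ satisfies
\[
d-2\leq\irr(X)\leq d-1 .
\]
\end{thm}

Bastianelli, Cortini, and De Poi \cite{BCD} proved this for $n=2$ and $n=3$, and they proved $\irr(X)\geq d-n$ in general. To our knowledge, $d-n$ has remained the best bound for arbitrary smooth hypersurfaces of dimension $n\geq4$. The bound $d-2$ is attained by the Fermat hypersurface in every even dimension; see Appendix \ref{appendix}. We do not obtain an explicit value of $d_0(n)$. We also do not classify the hypersurfaces with $\irr(X)=d-2$, or decide whether they exist in odd dimension.

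Write $N=n+1$, and let $\GG$ be the Grassmannian of lines in $\PP^N$.

\begin{defn}
A \emph{congruence} is a morphism $B\to\GG$ from a smooth projective variety of dimension $n$. Let $\pi\colon U\to B$ be the pullback of the universal line, and let $\mu\colon U\to\PP^N$ be the natural map. The congruence has \emph{first order} if $\mu$ is birational. We identify each fiber of $\pi$ with its image in $\PP^N$. A point of such a line is \emph{focal} if $d\mu$ is singular there.
\end{defn}

Thus a first order congruence has exactly one line through a general point of $\PP^N$. We will deduce Theorem \ref{mainThm} from the next statement.

\begin{thm}\label{congThm}
For each $n\geq 2$ there is a number $d_1(n)$ with the following property. Let $X\subset\PP^{N}$ be a smooth hypersurface of degree $d\geq d_1(n)$, and let $\ell$ be a general line of a first order congruence. Then at most two focal points of $\ell$ lie on $X$, and $\ell$ is transverse to $X$ at each of them.
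\end{thm}

\subsection{Previous work}
By a theorem of Max Noether, a smooth plane curve of degree $d\geq2$ has gonality $d-1$. The problem of extending this to hypersurfaces was taken up in \cite{BCD}, building on work of Lopez and Pirola \cite{LP}. The main observation of \cite{BCD} is that the fibers of a map $X\dto\PP^n$ of small degree are collinear, and that the lines they span form a first order congruence. The cases $n=2,3$ were then treated, with a description of the exceptions to $\irr(X)=d-1$, by means of the classification of first order congruences in $\PP^3$ and $\PP^4$. This classification goes back to Kummer; see \cite{Ran,DP}. Nothing comparable is available in higher dimensions.

Bastianelli, De Poi, Ein, Lazarsfeld, and Ullery \cite{BDELU} proved that $\irr(X)=d-1$ when $X$ is \emph{very general} and $d\geq2n+1$. They used the fact that a very general hypersurface contains no curves of small gonality. A special hypersurface can contain rational divisors and large linear spaces, so a different argument is needed here.

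Other questions about lines and arbitrary smooth hypersurfaces have seen recent progress. Yu \cite{Yu} proved the Debarre--de Jong conjecture on the lines contained in $X$, and Beheshti and Mukhopadhyay \cite{BM} studied lines with high contact. We will not use these results.

\subsection{Two enemies and a plan}

\subsubsection{Three planes}
The lines that meet three general planes in $\PP^4$ form a first order congruence. A hypersurface containing the three planes contains three focal points of a general line. Such a hypersurface is singular, so the proof of Theorem \ref{congThm} has to use smoothness.

One way to use it is the Lefschetz theorem. If three focal points lie on $X$, then one of them sweeps out a subvariety of dimension greater than $n/2$. When $X$ is smooth, this subvariety has degree divisible by $d$. That would settle the matter if first order congruences had bounded degree.

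\subsubsection{Congruences of unbounded degree}
They do not. Let $C\subset\PP^3$ be a smooth rational curve of degree $e$ that meets a line $\Lambda$ in $e-1$ points. The lines joining $\Lambda$ to $C$ form a first order congruence, and $e$ can be arbitrarily large. On the other hand, this congruence is simple inside each plane through $\Lambda$, where it is a pencil of lines. We will show that every first order congruence breaks into simple pieces in a similar way.

\subsubsection{The regulus map and grains}
Our plan loosely resembles the work of Katz and Zahl \cite{KZ} on the Kakeya problem in $\mathbb R^3$. They study a hypothetical counterexample through the way its planes turn along a tube, using the tangent planes of a regulus as a model. This leads to a dichotomy. In one branch the tubes are forced close to a variety of bounded degree in the space of lines. In the other, the tubes meeting two fixed tubes (a joint hairbrush) yield an impossible configuration. We borrow some of their vocabulary, though none of the estimates.

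We group the lines of a congruence into subvarieties of bounded degree, which we call grains. Initially each line is its own grain. Inside a grain, the first order motion of the lines is recorded by a regulus map. If this map never degenerates, the grains are \emph{rigid}, and we show that they merge into larger grains of bounded degree. After at most $n$ steps we reach \emph{flexible} grains. There the lines meeting two of the three focal loci form a family of positive dimension and bounded degree through a general point. This family must contain lines tangent to $X$, and the smoothness of $X$ then bounds $d$.

\subsection{Notation and bounded sets}\label{boundedSec}
We work over $\mathbb C$, and varieties are irreducible. We write $H$ and $\sigma$ for the hyperplane class of $\PP^N$ and the Pl\"ucker class of $\GG$, and also for their pullbacks. A prime divisor on $U$ is \emph{horizontal} if it dominates $B$.

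Most statements below involve an integer $D\geq 1$. A number is \emph{bounded} if it is at most a constant depending only on $n$ and $D$. A constructible set is \emph{bounded} if it is a member of a constructible family, over a base of finite type, that depends only on $n$ and $D$. In particular, bounds never depend on $d$, on $X$, or on the congruence. We use the following standard consequences of the existence of Chow varieties, Chevalley's theorem, and Noetherian induction.
\begin{itemize}
\item In a fixed projective space, a subvariety of bounded degree is a bounded set.
\item Bounded sets are preserved by Boolean operations and products, and by images and preimages under fixed morphisms.
\item The closure of a bounded set is bounded. Its irreducible components are bounded in number and in degree.
\end{itemize}

\begin{center}
\begin{tabular}{r|l|l}
Symbol & Object & Defined in\\ \hline
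$R$ & Focal divisor on $U$ & Section \ref{regulusSec}\\
$E$ & Horizontal part of $R$ lying over $X$ & Section \ref{structureSec}\\
$Y_t$ & Grain & Definition \ref{grainDef}\\
$Z_t$ & Focal points on $X$ of the lines in a grain & Definition \ref{grainDef}\\
$\wt Y_t$ & Smooth model of a grain & Lemma \ref{modelLem}\\
$\Gamma_w$ & Joint hairbrush through the point $w$ & Section \ref{killSec}
\end{tabular}
\end{center}

\section{Congruences}

\subsection{The regulus map}\label{regulusSec}
Let $\ell$ be the line of a first order congruence over a general point $b\in B$. On normal bundles, $d\mu$ induces a map
\[
T_bB\otimes\OO_\ell\longrightarrow N_{\ell/\PP^N}=\OO_\ell(1)^{\oplus n}.
\]
We call it the \emph{regulus map}. A vector in $T_bB$ determines the tangent planes along $\ell$ of a ruled surface, and these planes depend linearly on the point of $\ell$, as they do for a regulus. The zeros of the determinant are the focal points. Equivalently, the ramification divisor $R$ of $\mu$ satisfies
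\begin{equation}\label{focalEq}
R\sim K_U+(N+1)H,\qquad R\cdot\ell=n.
\end{equation}
We will need the same construction with another smooth variety in place of $\PP^N$.

\begin{lem}\label{regulusLem}
Let $U^\circ$ be a $\PP^1$-bundle over a smooth variety, with $\dim U^\circ=k$, and let $\nu\colon U^\circ\to\wt Y$ be a birational morphism to a smooth projective variety. Let $R_\nu$ be its ramification divisor, let $\ell$ be a general fiber, and put $p=R_\nu\cdot\ell\geq0$.
\begin{itemize}
\item[(a)] The scheme $\Mor(\PP^1,\wt Y)$ is smooth of dimension $k+p+2$ at each parametrization of $\nu|_\ell$.
\item[(b)] If a prime divisor has coefficient $\kappa\geq0$ in $R_\nu$, then its image has codimension at most $\kappa+1$ in $\wt Y$.
\end{itemize}
\end{lem}

\begin{proof}
Along $\ell$, the map $d\nu\colon\OO(2)\oplus\OO^{\oplus(k-1)}\to\nu^*T_{\wt Y}|_\ell$ is generically an isomorphism, and its determinant has $p$ zeros, counted with multiplicity. Hence $\nu^*T_{\wt Y}|_\ell$ has degree $p+2$ and no summand of negative degree. It therefore has $h^1=0$ and $h^0=k+p+2$, which gives (a) by \cite[II.1.7]{Kol}.

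If the image of the divisor has codimension $c$, then $d\nu$ has rank at most $k-c+1$ along the divisor. So $\det d\nu$ vanishes there to order at least $c-1$. This is (b).
\end{proof}

\subsection{From maps to congruences}
This subsection recalls the reduction made in \cite{BCD}; see also \cite{BDELU}. We use the following special case of \cite[Theorem 2.5]{BCD}.

\begin{thm}[Bastianelli--Cortini--De Poi]\label{CBThm}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\geq n+3$, and let $B$ be a smooth projective rational variety of dimension $n$. Let $\Sigma\subset B\times X$ be an $n$-dimensional variety that dominates both factors and has degree $m$ over $B$. Then $m\geq d-n$. If $m\leq2d-2n-3$, then the general fiber of $\Sigma\to B$ consists of collinear points.
\end{thm}

\begin{lem}\label{reductionLem}
Let $X\subset\PP^N$ be a smooth hypersurface of degree $d\geq2n+1$, and let $f\colon X\dto\PP^n$ be dominant of degree $\delta\leq d-3$. Then there is a first order congruence whose general line meets $X$ at focal points with total multiplicity at least $d-\delta$.
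\end{lem}

\begin{proof}
By Theorem \ref{CBThm}, we have $\delta\geq d-n\geq2$, and a general fiber of $f$ spans a line. These lines define a congruence $B\to\GG$, with $B$ birational to $\PP^n$. The closure of the graph of $f$ is a prime divisor $X'\subset U$. It is birational to $X$ and has degree $\delta$ over $B$. Since $X$ is of general type, it is not covered by lines. Hence $\mu(U)$ strictly contains $X$, so $\mu$ is surjective and generically finite.

The divisor $\mu^*X$ has degree $d$ over $B$, and $2\delta>d$. Thus $X'$ has coefficient one in $\mu^*X$. No other component dominates $X$. Indeed, a horizontal component has degree at most $d-\delta\leq n<d-n$ over $B$, so Theorem \ref{CBThm} applies to it, while a non-horizontal component is a union of lines. Therefore
\[
(\deg\mu)\,X=\mu_*\mu^*X=X,
\]
and $\mu$ is birational. The components of $\mu^*X-X'$ are contracted by $\mu$, so they lie in $R$. Finally, $(\mu^*X-X')\cdot\ell=d-\delta$.
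\end{proof}

\section{The structure of a counterexample}\label{structureSec}

From here through Section \ref{killSec}, we fix a first order congruence and a smooth hypersurface $X=\{F=0\}\subset\PP^N$ of degree $d\geq n+2$. Let $E\leq R$ be the reduced sum of the horizontal components of $R$ that $\mu$ maps into $X$. For a general line $\ell$, the focal points that lie on $X$ are the points of $E\cap\ell$.

\subsection{Tangent lines come in large families}
Define
\[
\Theta=\Big\{(w,z)\in\PP^N\times\PP^N\colon \sum_i w_i\,\partial_iF(z)=0\Big\}.
\]
For $z\in X$, the condition says that $w$ lies in the tangent hyperplane to $X$ at $z$. The next lemma is the only place where the proof of Theorem \ref{congThm} uses smoothness. Its proof is the projective bundle argument familiar from Franchetta-type problems; see for example \cite{PSY}.

\begin{lem}\label{polarLem}
Let $W\subset\Theta$ be a closed set whose fiber $W_w$ is nonempty for general $w\in\PP^N$. Then for general $w$, the degrees of the irreducible components of $W_w$ sum to at least $d-1$.
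\end{lem}

\begin{proof}
Among the components of $W$ that dominate the first factor, choose one of largest dimension. Call it $W'$, and write $\dim W'=N+e$. For general $w$, the fiber $W'_w$ is a union of components of $W_w$. Its degree is the positive integer $[W']\cdot H_1^NH_2^e$, where $H_1$ and $H_2$ are the hyperplane classes of the two factors.

Since $X$ is smooth, the forms $\partial_iF$ have no common zero in $\PP^N$. Hence $\Theta$ is a projective bundle over the second factor, and its Chow ring is generated over $\mathbb Z$ by $H_1$ and $H_2$. In $\PP^N\times\PP^N$ we therefore have
\[
[W']=Q(H_1,H_2)\cdot\big(H_1+(d-1)H_2\big)
\]
for some polynomial $Q$ with integer coefficients. As $H_1^{N+1}=0$, the degree of $W'_w$ is divisible by $d-1$.
\end{proof}

\begin{cor}\label{transverseCor}
A general line $\ell$ of the congruence is transverse to $X$ at each point of $E\cap\ell$.
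\end{cor}

\begin{proof}
Otherwise there is a component $E'$ of $E$ such that a general line $\ell$ is tangent to $X$ at the points of $E'\cap\ell$. For general $w$, let $\ell_w$ be the unique line of the congruence through $w$. Let $W$ be the closure of the set of pairs $(w,z)$ with $w$ general and $z\in E'\cap\ell_w$. Then $W\subset\Theta$. By \eqref{focalEq}, its general fiber consists of at most $n<d-1$ points. This contradicts Lemma \ref{polarLem}.
\end{proof}

\subsection{Grains}

\begin{defn}\label{grainDef}
A \emph{graining} is a dominant rational map $\psi\colon B\dto T$ with irreducible general fibers. We allow $T$ to be a point. Replacing $B$ and $T$ by smooth projective birational models does not change the general line or its focal points, so we may assume that $\psi$ is a morphism. For general $t\in T$, put
\[
B_t=\psi^{-1}(t),\qquad U_t=\pi^{-1}(B_t),\qquad Y_t=\mu(U_t),\qquad Z_t=\mu(E\cap U_t)\subset X.
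\]
We call $Y_t$ a \emph{grain}, and we denote its dimension by $k$. The graining has \emph{complexity at most $D$} if, for general $t$, both $Y_t$ and the image of $B_t$ in $\GG$ have degree at most $D$.
\end{defn}

Because $\mu$ is birational, the maps $U_t\to Y_t$ and $B_t\to\GG$ are birational onto their images. The grains are the closures of the general fibers of
\[
\varphi=\psi\circ\pi\circ\mu^{-1}\colon\PP^N\dto T.
\]

Focal points depend on how a line moves in all directions, including those that leave its grain. Even so, they are controlled by the complexity of the grain.

\begin{lem}\label{focalLem}
If a graining has complexity at most $D$, then $Z_t$ is bounded for general $t$.
\end{lem}

\begin{proof}
The variety $U_t$ is smooth with trivial normal bundle in $U$, and it is not contained in $R$. By \eqref{focalEq}, the restriction $R|_{U_t}$ is an effective divisor of class $K_{U_t}+(N+1)H$.

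Put $L=H+\sigma$. The map $U_t\to\PP^N\times\GG$ is birational onto the universal line over the image of $B_t$. That variety is bounded, so $e=L^k\cdot U_t$ is bounded. Let $C\subset U_t$ be the preimage of a general linear section of codimension $k-1$ in the Segre--Pl\"ucker embedding. Then $C$ is a smooth curve birational to a curve of degree $e$, so its genus is at most $e^2$. By adjunction $K_{U_t}\cdot C\leq2e^2$. Also $H\cdot C\leq e$. Hence
\begin{equation}\label{focalBound}
R|_{U_t}\cdot L^{k-1}\leq 2e^2+(N+1)e.
\end{equation}

Every component of $E\cap U_t$ has dimension $k-1$. The locus in $E$ where $E\to B$ is not quasi-finite has dimension at most $n-1$, so it meets a general $U_t$ in dimension at most $k-2$. Thus every component of $E\cap U_t$ dominates $B_t$, and so it maps birationally onto its image in $\PP^N\times\GG$. Since $L$ is nef, \eqref{focalBound} bounds the total degree of these images. The set $Z_t$ is their projection to $\PP^N$.
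\end{proof}

\subsection{Smooth models of grains}
Grains may be singular, so we choose resolutions for them in advance. For a subvariety $Y\subset\PP^N$ of degree at most $D$, let $I(Y)$ be the space of forms of degree $D$ that vanish on $Y$. Its zero set is $Y$. We regard $I(Y)$ as a point of $\Gr_D$, the disjoint union of the Grassmannians of subspaces of the space of forms of degree $D$.

\begin{lem}\label{modelLem}
The points $I(Y)$, for $Y$ of degree at most $D$, can be partitioned into finitely many locally closed varieties $P\subset\Gr_D$ with the following property. For each $P$ there is a smooth projective family $\mathcal Y\subset P\times\PP^M$ over $P$, and a morphism $\mathcal Y\to\PP^N$, that maps the fiber $\wt Y$ over $I(Y)$ birationally onto $Y$. The inverse $Y\dto\wt Y\subset\PP^M$ is given by forms of bounded degree. If $Y=\PP^N$, then $\wt Y=\PP^N$.
\end{lem}

\begin{proof}
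The points $I(Y)$ form a constructible set. We treat the point $I(\PP^N)=0$ separately. Over any other irreducible locally closed piece $P$, the zero sets form a family with irreducible fibers. Resolve the component of its total space that dominates $P$. After shrinking $P$, the resolution is smooth over $P$ and is birational on each fiber. Shrink $P$ further, so that it is affine and the inverse of the resolution is given by forms on $\PP^N$, with coefficients regular on $P$, that do not all vanish identically on any fiber. Now apply Noetherian induction to what remains.
\end{proof}

For each $D$ we fix such a choice. It is independent of $X$ and of the congruence.

\section{Dichotomy: rigid or flexible}\label{dichotomySec}

Consider a graining of complexity at most $D$. For general $t$, the points $I(Y_t)$ lie in a single piece $P$ from Lemma \ref{modelLem}, and we have a birational map
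\[
\nu\colon U_t\dto\wt Y_t.
\]
Its indeterminacy locus has codimension at least two, so it does not dominate $B_t$. Hence $\nu$ is a morphism over a dense open subset of $B_t$, and Lemma \ref{regulusLem} applies. The number
\[
p=R_\nu\cdot\ell
\]
counts the zeros of the determinant of the regulus map inside the grain,
\[
T_bB_t\otimes\OO_\ell\longrightarrow N_{\nu(\ell)/\wt Y_t}.
\]
The curves $\nu(\ell)$ form an algebraic family in $\mathcal Y$, so $p$ is constant for $b$ in a dense open subset of $B$.

\begin{defn}
The graining is \emph{rigid} (with parameter $D$) if $p=0$. It is \emph{flexible} (with parameter $D$) if $p>0$.
\end{defn}

\begin{rem}\label{pointRem}
If $T$ is a point, then $\wt Y_t=\PP^N$ and $p=n$ by \eqref{focalEq}. Thus every rigid graining has $\dim T\geq1$.
\end{rem}

\section{Growing the rigid grains}

The goal of this section is the following proposition, which does not involve $X$.

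\begin{prop}\label{growProp}
For each $D$ there is a number $D'=D'(n,D)$ such that the following holds. If a first order congruence has a rigid graining of complexity at most $D$, then it has a graining of complexity at most $D'$ whose grains have strictly larger dimension.
\end{prop}

Fix such a graining, and put $q=\dim T=N-k\geq1$. Distinct general points of $T$ give distinct grains, so the map $h(t)=I(Y_t)$ is birational onto its image in $\Gr_D$. We choose the smooth projective model $T$ so that $h$ is a morphism. Let $A$ be the pullback under $h$ of the Pl\"ucker class. It is big and base point free.

\subsection{The plane map determines the grains}
Consider the plane map $w\mapsto T_wY_{\varphi(w)}$. We have no bound on its degree. We will show, however, that this one degree bounds $-K_T$ from below and $A$ from above, so it cancels when the two are compared. To bound $A$, we recover the equations of a grain by repeated differentiation. This device comes from the theory of extactic divisors of foliations \cite{Per}.

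\begin{lem}\label{planeLem}
Let $m=\binom{N+D}{N}$ and $\eps=1/(4mD^2)$. Then $K_T+\eps A$ is not pseudo-effective.
\end{lem}

\begin{proof}
The map $\varphi$ is defined outside a set of codimension at least two in $\PP^N$, so the pullback of a divisor class on $T$ has a well-defined degree. Write $\varphi^*K_T=\OO(-g)$. Pulling back $q$-forms gives a nonzero section $\omega$ of $\Omega^q_{\PP^N}(g)$. In particular $g\geq1$. In affine coordinates $x_1,\dots,x_N$, the coefficients of $\omega$ are polynomials of degree at most $g$. At a general point $w$, the form $\omega(w)$ is decomposable, and its kernel is $T_wY_{\varphi(w)}$.

For each set $J$ of $k-1$ indices, define a vector field $v_J$ by
\[
\omega\wedge dx_J=\iota_{v_J}(dx_1\wedge\dots\wedge dx_N).
\]
These fields have polynomial coefficients of degree at most $g$. They are tangent to the grains, and at a general point they span the tangent space of the grain.

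Let $w$ be general, let $Y=Y_{\varphi(w)}$, and let $G$ be a polynomial of degree at most $D$. If $G|_Y\neq0$, then $G|_Y$ vanishes at $w$ to order at most $D^2$. This follows from B\'ezout's theorem on a general curve section of $Y$ through $w$. Consequently $G\in I(Y)$ if and only if
\[
(v_{J_1}\cdots v_{J_j}G)(w)=0\qquad\text{for all }0\leq j\leq D^2\text{ and all }J_1,\dots,J_j.
\]
So $I(Y)$ is the kernel of a matrix with $m$ columns, whose entries are polynomials in $w$ of degree at most $D+D^2g\leq2D^2g$. Choose a maximal set of rows that are independent for general $w$. Up to sign, their maximal minors are Pl\"ucker coordinates of the kernel. It follows that $\deg\varphi^*A\leq2mD^2g$, and hence
\[
\deg\varphi^*(K_T+\eps A)\leq-g/2<0.
\]
Since $\varphi$ is dominant, an effective divisor on $T$ pulls back to a divisor of non-negative degree. By continuity, the same is true of a pseudo-effective class.
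\end{proof}

\subsection{Finding bounded families of grains}
We use two results from birational geometry. They were combined in a similar way in the study of Fujita invariants \cite{HJ}.

\begin{thm}[Birkar--Cascini--Hacon--McKernan; {\cite[Corollary 1.3.3]{BCHM}}]\label{BCHMThm}
Let $(T,\Delta)$ be a $\mathbb Q$-factorial projective klt pair such that $K_T+\Delta$ is not pseudo-effective. Then some $(K_T+\Delta)$-minimal model program ends with a Mori fiber space.
\end{thm}

\begin{thm}[Birkar; {\cite[Theorem 1.1]{Bir}}]\label{BABThm}
Fano varieties of a fixed dimension with canonical singularities form a bounded family. In particular, their anticanonical volumes are bounded above in terms of the dimension.
\end{thm}

\begin{lem}\label{mmpLem}
There is a dominant rational map $T\dto T'$ with the following property. Its general fiber is irreducible of positive dimension, and the closure $T_s\subset\Gr_D$ of the image of this fiber under $h$ has bounded degree.
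\end{lem}

\begin{proof}
Let $A_1\in|A|$ be general. By Lemma \ref{planeLem} and Theorem \ref{BCHMThm}, there is a $(K_T+\eps A_1)$-minimal model program $T\dto T^+$ that ends with a Mori fiber space $T^+\to T'$. The same steps form such a program for every general member of $|A|$. So we may assume that $A_1$ is smooth and that none of its components is contracted. Let $A^+$ be its transform on $T^+$.

Every divisor that is exceptional over $T^+$ has non-negative discrepancy for $(T,\eps A_1)$. Discrepancies do not decrease during the program \cite[Lemma 3.38]{KM}. Hence $T^+$ has canonical singularities, and so does a general fiber $\Phi$ of $T^+\to T'$.

The relative Picard number is one, so the effective divisor $A^+$ is nef on $\Phi$. The divisor $-K_\Phi-\eps A^+|_\Phi$ is ample. Thus $\Phi$ is Fano, and
\[
\vol(A^+|_\Phi)\leq\eps^{-\dim\Phi}\vol(-K_\Phi).
\]
The right side is bounded by Theorem \ref{BABThm}. On $\Phi$, the map $h$ is birational onto its image and is given by sections of $A^+|_\Phi$. Therefore $\deg T_s\leq\vol(A^+|_\Phi)$.
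\end{proof}

\subsection{Concluding the proof}
Rigidity has not been used so far. Its role is to ensure that a grain determines its lines up to finitely many choices.

\begin{proof}[Proof of Proposition \ref{growProp}]
The composite $B\dto T\dto T'$ is a graining, and its grains have dimension greater than $k$. Let $B_s$ be its fiber over a general point $s\in T'$. It suffices to show that the image of $B_s$ in $\GG$ is bounded, since the new grain is the union of the corresponding lines.

Let $\mathcal Y\to P$ be the family from Lemma \ref{modelLem} that contains the models $\wt Y_t$. The lines of $B_t$ cover $Y_t$, and $Y_t\dto\wt Y_t$ is given by forms of bounded degree. So for general $\ell$, the curve $\nu(\ell)\subset\PP^M$ has degree at most some bounded number $D_1$.

Let $\mathcal M\to P$ parametrize the morphisms from $\PP^1$ to fibers of $\mathcal Y$ that have degree at most $D_1$ in $\PP^M$ and degree one in $\PP^N$. This is a quasi-projective scheme with a natural map to $\GG$. It belongs to a finite list that depends only on $n$ and $D$. Let $\mathcal M_s$ be its restriction to $T_s\cap P$. By Lemma \ref{mmpLem}, the set $\mathcal M_s$ is bounded.

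Let $\mathcal N\subset\mathcal M_s$ be the closure of the set of parametrizations of the curves $\nu(\ell)$, as $\ell$ runs over the general lines of $B_s$. It is irreducible and dominates $T_s$. Its general fiber has dimension $(k-1)+3=k+2$. Since $p=0$, Lemma \ref{regulusLem}(a) says that the fiber of $\mathcal M_s\to T_s$ also has dimension $k+2$ at a general point of $\mathcal N$. At that point, $\mathcal M_s$ has dimension at most $\dim T_s+k+2=\dim\mathcal N$. Thus $\mathcal N$ is an irreducible component of $\mathcal M_s$, and so it is bounded. The closure of its image in $\GG$ is the image of $B_s$.
\end{proof}

\section{Killing the flexible grains}\label{killSec}

We now show that a counterexample of large degree cannot have flexible grains.

\begin{prop}\label{killProp}
For each $D$ there is a number $C(n,D)$ such that the following holds. Suppose that the congruence has a flexible graining of complexity at most $D$, and that at least three focal points of a general line lie on $X$. Then $d\leq C(n,D)$.
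\end{prop}

We assume these hypotheses for the rest of the section. For general $w\in\PP^N$, put $t=\varphi(w)$ and define the joint hairbrush through $w$ by
\[
\Gamma_w=\{(z,z')\in Z_t\times Z_t\colon z\neq z',\text{ and } w,z,z'\text{ are collinear}\}.
\]
Over a dense open subset of $\PP^N$, these sets are the fibers of a constructible set $\Gamma\subset\PP^N\times X\times X$.

\subsection{The joint hairbrush moves}
The idea is that the three focal points together impose at most $p$ conditions on a line inside the grain. If we release the most expensive of them, the line can move.

\begin{lem}\label{moveLem}
For general $w$, the set $\Gamma_w$ is infinite.
\end{lem}

\begin{proof}
The set of $w$ for which $\Gamma_w$ is infinite is constructible. It is therefore enough to consider a general $t$, a general line $\ell$ of $B_t$, and a general point $w\in\ell$. The map $\wt Y_t\to Y_t$ is an isomorphism over a neighborhood of $w$. Let $\wt w$ be the preimage of $w$.

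Choose three distinct points $x_1,x_2,x_3\in E\cap\ell$. For each $i$, let $E_i$ be a component of $E\cap U_t$ through $x_i$; these components need not be distinct. Let $\kappa_i\geq0$ be the coefficient of $E_i$ in $R_\nu$. The point $x_i$ contributes at least $\kappa_i$ to $R_\nu\cdot\ell$, so
\[
\kappa_1+\kappa_2+\kappa_3\leq p.
\]
Order the points so that $\kappa_1\leq\kappa_2\leq\kappa_3$. Then
\begin{equation}\label{slackEq}
\kappa_1+\kappa_2\leq p-1.
\end{equation}
This is immediate if $\kappa_3\geq1$. If $\kappa_3=0$, then the left side is zero, and $p\geq1$ by flexibility.

Let $\wt Z_i\subset\wt Y_t$ be the closure of $\nu(E_i)$. It maps into $Z_t$, and by Lemma \ref{regulusLem}(b) it has codimension at most $\kappa_i+1$. Consider the morphisms $u\colon\PP^1\to\wt Y_t$ that satisfy
\begin{equation}\label{conditionsEq}
u(0)=\wt w,\qquad u(1)\in\wt Z_1,\qquad u(\infty)\in\wt Z_2.
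\end{equation}
One of them is the parametrization $u_0$ of $\nu|_\ell$ for which $0,1,\infty$ correspond to $w,x_1,x_2$. The conditions \eqref{conditionsEq} define the preimage of a subvariety of codimension at most $k+\kappa_1+\kappa_2+2$ in the smooth variety $\wt Y_t^{\,3}$. By Lemma \ref{regulusLem}(a) and \eqref{slackEq}, the set of solutions has dimension at least
\[
(k+p+2)-(k+\kappa_1+\kappa_2+2)\geq1
\]
at $u_0$.

Each solution $u$ near $u_0$ has degree one in $\PP^N$, so it parametrizes a line through $w$. The images $z,z'$ of $u(1),u(\infty)$ are distinct, and hence $(z,z')\in\Gamma_w$. The three points $w,z,z'$ determine the parametrized line. They also determine its lift $u$, because $\wt Y_t\to Y_t$ is an isomorphism near $w$. Thus $\Gamma_w$ is infinite.
\end{proof}

\subsection{The joint hairbrush contains a tangent line}

\begin{lem}\label{tangentLem}
For general $w$, the closure $\overline{\Gamma_w}\subset X\times X$ meets the diagonal. If $(z,z)\in\overline{\Gamma_w}$, then $(w,z)\in\Theta$.
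\end{lem}

\begin{proof}
Projection from $w$ identifies $\PP^N\setminus\{w\}$ with the total space of the line bundle $\OO(1)$ on $\PP^n$. Since $w\notin X$, it restricts to a finite morphism $\rho\colon X\to\PP^n$. On $\overline{\Gamma_w}$ we have $\rho(z)=\rho(z')$.

By Lemma \ref{moveLem}, there is a non-constant map $(z,z')$ from a smooth projective curve $C$ to $\overline{\Gamma_w}$. The resulting map $\gamma=\rho\circ z=\rho\circ z'$ is non-constant, as $\rho$ is finite. So $z$ and $z'$ are two sections of the line bundle $\gamma^*\OO(1)$, which has positive degree. Their difference must vanish somewhere. This proves the first assertion.

Now suppose that $(z,z)\in\overline{\Gamma_w}$. Then $(z,z)$ is a limit, in the classical topology, of pairs of distinct points with the same image under $\rho$. Hence $\rho$ is ramified at $z$. This means that the line through $w$ and $z$ is tangent to $X$ at $z$.
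\end{proof}

\subsection{Concluding the proof}

\begin{proof}[Proof of Proposition \ref{killProp}]
Define the closed set
\[
W=\{(w,z)\in\PP^N\times X\colon(w,z,z)\in\overline\Gamma\}\cap\Theta.
\]
For general $w$, the fiber of $\overline\Gamma$ over $w$ is $\overline{\Gamma_w}$. By Lemma \ref{tangentLem}, the fiber $W_w$ is nonempty and is equal to $\{z\colon(z,z)\in\overline{\Gamma_w}\}$.

The set $Z_t$ is bounded by Lemma \ref{focalLem}. The sets $\Gamma_w$, $\overline{\Gamma_w}$, and $W_w$ are obtained from $Z_t$ and $w$ by the operations listed in Section \ref{boundedSec}, without reference to $F$. So the degrees of the components of $W_w$ have bounded sum. By Lemma \ref{polarLem}, this sum is at least $d-1$. Hence $d$ is bounded.
\end{proof}

\section{Wrap-up}

\begin{proof}[Proof of Theorem \ref{congThm}]
Using the constants from Propositions \ref{growProp} and \ref{killProp}, define
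\[
D_0=1,\qquad D_{i+1}=D'(n,D_i),\qquad d_1(n)=n+2+\max_{0\leq i\leq n}C(n,D_i).
\]
Let $d\geq d_1(n)$. Transversality is Corollary \ref{transverseCor}.

The identity map of $B$ is a graining of complexity $D_0$, and its grains are lines. If the current graining is rigid with parameter $D_i$, we use Proposition \ref{growProp} to replace it by one of complexity at most $D_{i+1}$ with larger grains. A grain has dimension at most $n+1$, and in the case of equality the graining is flexible by Remark \ref{pointRem}. So for some $i\leq n$ we reach a flexible graining of complexity at most $D_i$. Since $d>C(n,D_i)$, Proposition \ref{killProp} shows that at most two focal points of a general line lie on $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainThm}]
Put $d_0(n)=\max\{2n+1,d_1(n)\}$. Suppose that $d\geq d_0(n)$ and $\irr(X)\leq d-3$. By Lemma \ref{reductionLem}, there is a first order congruence whose general line meets $X$ at focal points with total multiplicity at least three. By Theorem \ref{congThm}, this multiplicity is at most two. Hence $\irr(X)\geq d-2$. The upper bound comes from projection from a point of $X$.
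\end{proof}

\appendix
\section{The Fermat example}\label{appendix}

The following well-known construction shows that the lower bound in Theorem \ref{mainThm} is sharp in every even dimension. Let $n=2a$ and $d\geq3$, and let
\[
X=\Big\{\sum_{i=0}^{a}(x_i^d+y_i^d)=0\Big\}\subset\PP^{2a+1}.
\]
Choose distinct numbers $\zeta$ and $\zeta'$ with $\zeta^d=(\zeta')^d=-1$. The linear spaces
\[
\Lambda=\{x_i=\zeta y_i\text{ for all }i\},\qquad\Lambda'=\{x_i=\zeta'y_i\text{ for all }i\}
\]
are disjoint $a$-planes in $X$. Each point outside $\Lambda\cup\Lambda'$ lies on exactly one line that meets both. This defines a rational map $X\dto\Lambda\times\Lambda'$.

Take points of $\Lambda$ and $\Lambda'$ with $y$-coordinates $(u_i)$ and $(v_i)$. The line joining them is tangent to $X$ at the first point exactly when $(1-\zeta'/\zeta)\sum_i u_i^{d-1}v_i=0$, and there is a symmetric condition at the second point. A general joining line is therefore transverse to $X$ at both points, and it meets $X$ with total multiplicity $d-2$ elsewhere. So the map is dominant of degree $d-2$, and its target is rational. Together with Theorem \ref{mainThm}, this gives an exact value.

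\begin{cor}
If $n$ is even and $d\geq d_0(n)$, then the Fermat hypersurface of dimension $n$ and degree $d$ has degree of irrationality $d-2$.
\end{cor}

\end{document}
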